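\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb}
\usepackage{enumerate}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{setting}[theorem]{Setting}
\numberwithin{equation}{section}

\newcommand{\Prim}{\operatorname{Prim}}
\newcommand{\Ped}{\operatorname{Ped}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Ker}{\operatorname{Ker}}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\ad}{\operatorname{ad}}
\newcommand{\CC}{\mathbb C}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\RR}{\mathbb R}
\newcommand{\TT}{\mathbb T}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\Bc}{\mathcal B}
\newcommand{\Hc}{\mathcal H}
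\newcommand{\Kc}{\mathcal K}
\newcommand{\Mc}{\mathcal M}
\newcommand{\Oc}{\mathcal O}
\newcommand{\Qc}{\mathcal Q}
\newcommand{\Tc}{\mathcal T}
\newcommand{\Uc}{\mathcal U}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fl}{\mathfrak l}
\newcommand{\cu}[1]{\langle #1\rangle}

\title[Groups with stably finite $C^*$-algebras]{AF-embeddability for almost connected groups\\ with stably finite $C^*$-algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\parskip4pt

\begin{abstract}
We prove that the full or reduced $C^*$-algebra of a second countable, almost connected group $G$ is AF-embeddable if and only if it is stably finite. In particular, $C^*_r(G)$ is AF-embeddable if $G$ is unimodular, and so is $C^*(G)$ if $G$ is connected and $\Prim(G)$ is $T_1$. The main step is to show that a separable, nuclear, stably finite $C^*$-algebra is AF-embeddable when sufficiently many of its quotients satisfy the UCT. This also applies to all separable stably finite $C^*$-algebras of type~I, and to all separable stably finite crossed products $C_0(X)\rtimes\ZZ^d$.
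\end{abstract}

\maketitle

\section{Introduction}

A $C^*$-algebra that embeds into an AF-algebra is quasi-diagonal, and a quasi-diagonal $C^*$-algebra is stably finite. Whether these implications can be reversed for separable nuclear $C^*$-algebras is a question that goes back to Blackadar and Kirchberg \cite{BK97}.

This paper treats that question for the $C^*$-algebras of connected and almost connected groups. I.~Belti\c t\u a and D.~Belti\c t\u a showed in \cite{BB18} that such algebras can fail to be quasi-diagonal even for solvable groups. In \cite[Th.~5.3]{BB21} they proved that $C^*(G)$ and $C^*_r(G)$ are AF-embeddable if $G$ is a simply connected Lie group whose primitive ideal space $\Prim(G)$ is $T_1$. Their method rests on Gabe's theorem \cite{Ga20}, which requires the absence of nonempty quasi-compact open sets of primitive ideals. They later found that solvable groups having such open sets may or may not have AF-embeddable $C^*$-algebras, and they began the study of stable finiteness in this setting \cite{BB23}.

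Our main result is that stable finiteness is the only obstruction: \emph{if $G$ is a second countable, almost connected, locally compact group, then each of $C^*(G)$ and $C^*_r(G)$ is AF-embeddable if and only if it is stably finite} (Theorem~\ref{main}). It follows that $C^*_r(G)$ is AF-embeddable whenever such a group is unimodular (Corollary~\ref{unimodular}). It also follows that the theorem of \cite{BB21} holds for all second countable connected groups with $T_1$ primitive ideal spaces, whether or not they are simply connected or Lie (Corollary~\ref{T1}). We do not obtain a Lie algebraic test for stable finiteness in the non-unimodular case.

The group theorem is deduced from a general one. Let $A$ be separable and nuclear, and suppose that the universal coefficient theorem (UCT) holds for the quotients of $A$ by the ideals invariant under some action of a connected group, possibly the trivial one. Then $A$ is AF-embeddable if and only if it is stably finite (Theorem~\ref{abstract}). The closest earlier results concern residually stably finite type~I algebras \cite{Sp88}, algebras with a faithful tracial state \cite{TWW17,Sc20}, traceless algebras \cite{Ga20}, and certain extensions of quasi-diagonal algebras \cite{BD04,Mo21}. The recent survey \cite[\S\S 2, 4]{Sc26} lists as open whether stably finite type~I algebras are AF-embeddable, or even quasi-diagonal, and also the AF-embedding problem for $C(X)\rtimes\ZZ^2$. Corollaries~\ref{typeI} and~\ref{crossed} show that stable finiteness suffices in both cases. The latter extends the equivalence proved by Pimsner for $C(X)\rtimes\ZZ$ \cite{Pi83}.

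The proof uses a maximal chain of ideals with stably finite quotients. At each jump of this chain, the theorems of Gabe and Schafhauser provide an AF-embedding that annihilates the range of the index map. For a finite chain one could conclude by the extension technique of Spielberg \cite{Sp88} and Brown--Dadarlat \cite{BD04}, which Moutzouris \cite{Mo21} has already combined with Schafhauser's theorem. Our key technical result, Theorem~\ref{chain}, deals with chains of arbitrary order type. It borrows two further ideas. One is interpolation along a quasi-central approximate unit, from Voiculescu's work on homotopy invariance \cite{Vo91}. The other is Dadarlat's use of stable uniqueness to construct AF-embeddings \cite{Da05}. What is new is the construction of the chain, and a way of passing along it without accumulating errors.

The plan is the following. Section~\ref{prelim} contains preliminaries on traces and approximately multiplicative maps. The embedding theorem for chains of ideals is proved in Section~\ref{chains}. In Section~\ref{finite} we construct such a chain in a stably finite algebra and obtain the general theorem. Section~\ref{groups} is devoted to almost connected groups, and Section~\ref{primitive} to primitive quotients and the $T_1$ condition.

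\section{Preliminaries}\label{prelim}

Ideals are closed and two-sided. We write $A^+$ for $A$ with a new unit adjoined, $\Mc(A)$ for the multiplier algebra, $\Qc$ for the universal UHF-algebra, and $\Kc$ for the compact operators on $\Hc=\ell^2$. General references are \cite{Bl98,BO08,Pe79,Wi07}.

\subsection{Stable finiteness and traces}
The algebra $A$ is \emph{stably finite} if every isometry in every $M_n(A^+)$ is unitary. By \cite[Prop.~2.1]{BB23}, this is equivalent to the condition
\begin{equation}\label{sf}
p\in M_n(A)\text{ a projection},\quad [p]=0\in K_0(A)\quad\Longrightarrow\quad p=0.
\end{equation}

The class of separable nuclear algebras satisfying the UCT contains the separable type~I algebras. It is closed under stable isomorphism, countable inductive limits, and crossed products by $\ZZ$ and $\RR$, and it has the two-out-of-three property for extensions \cite{RS87}. If $B$ is in this class, and $C$ is separable with $K_1(C)=0$ and $K_0(C)$ divisible, then
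\begin{equation}\label{uct}
KK^i(B,C)\cong\Hom(K_i(B),K_0(C)),\qquad i=0,1.
\end{equation}

A \emph{trace} on a $C^*$-algebra $J$ will mean a densely defined, lower semicontinuous trace, or equivalently a positive tracial functional on the Pedersen ideal $\Ped(J)$. It induces $\tau_*\colon K_0(J)\to\RR$, with $\tau_*([p]-[q])=\tau(p-q)$ for projections $p,q\in M_n(J^+)$ such that $p-q\in M_n(\Ped(J))$. Its kernel is the ideal $\{x\mid\tau(x^*x)=0\}$.

We call $J$ \emph{compact} if $\Prim(J)$ is quasi-compact. In that case $\Ped(J)$ contains a full positive element $a$, which generates $\Ped(J)$ as an algebraic ideal. The traces with $\tau(a)=1$ then form a compact set for pointwise convergence on $\Ped(J)$.

If $J$ is an ideal of $A$, we put
$$H_A(J):=\Ker\bigl(K_0(J)\to K_0(A)\bigr).$$
This is the range of the index map $K_1(A/J)\to K_0(J)$. Let $T_A(J)$ be the cone of traces $\tau$ on $J$ with $\tau_*(H_A(J))=0$.

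\begin{lemma}\label{traces}
Let $N\subseteq J$ be ideals of $A$, and let $\tau\in T_A(J)$.
\begin{enumerate}[\rm(i)]
\item The restriction of $\tau$ to $N$ belongs to $T_A(N)$.
\item If $\tau$ vanishes on $N$, then the induced trace on $J/N$ vanishes on every projection $p\in M_n(J/N)$ with $[p]=0$ in $K_0(A/N)$.
\end{enumerate}
\end{lemma}

\begin{proof}
For (i), note that $H_A(N)$ maps into $H_A(J)$. In (ii), $[p]$ lies in the range of the index map $K_1(A/J)\to K_0(J/N)$, which factors through $H_A(J)$.
\end{proof}

\subsection{Approximately multiplicative maps}
Until the end of Section~\ref{chains}, $A$ is separable and nuclear, and a \emph{map} on $A$ is a completely positive contraction. For finite $F\subseteq A$ we put $\|\phi-\psi\|_F=\max_{a\in F}\|\phi(a)-\psi(a)\|$. We call $\phi$ \emph{$(F,\delta)$-multiplicative} if $\|\phi(ab)-\phi(a)\phi(b)\|<\delta$ for $a,b\in F$. The direct sum of $N\le\infty$ copies of $\phi$ is denoted by $\phi^N$.

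Let $I$ be an ideal and let $V\subseteq K_0(A/I)$ be a finitely generated subgroup. Once projections representing its generators are fixed, every sufficiently multiplicative map $\phi\colon A\to C$ that vanishes on $I$ induces a homomorphism $\phi_*\colon V\to K_0(C)$. This is additive in $\phi$, natural in $C$, and unchanged by small perturbations. Two choices of representatives give the same result when $\phi$ is sufficiently multiplicative. We suppress these choices as usual.

For each ideal $I$, fix a representation $\pi_I$ of $A$ on $\Hc$, with kernel $I$, that is unitarily equivalent to $(\pi_I\oplus0)^\infty$. Thus $\pi_A=0$. The next lemma is a standard consequence of nuclearity.

\begin{lemma}\label{close}
For every ideal $I$, finite set $F\subseteq A$ and $\varepsilon>0$, there are a finite set $S\subseteq A$ and $\delta>0$ with the following property. If $\gamma\colon A\to\Bc(\Hc)$ is $(S,\delta)$-multiplicative and $\bigl|\|\gamma(a)\|-\|a+I\|\bigr|<\delta$ for $a\in S$, then $\|u(\gamma\oplus0)^\infty u^*-\pi_I\|_F<\varepsilon$ for some unitary $u$.
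\end{lemma}

\begin{proof}
Otherwise, take counterexamples $\gamma_n$ for an exhausting sequence of pairs $(S,\delta)$. The maps $(\gamma_n\oplus0)^\infty$ induce a unital $*$-morphism
$$(A/I)^+\to\ell^\infty(\Bc(\Hc))/c_0(\Bc(\Hc)),$$
whose range commutes with a unital copy of $\Oc_2$. This morphism is full, because the image of a nonzero positive element is represented by operators of infinite multiplicity whose norms are eventually bounded below. The constant sequence $\pi_I$ gives another morphism with these properties.

Two unital, full, nuclear $*$-morphisms from a separable exact algebra, each commuting with a unital copy of $\Oc_2$, are approximately unitarily equivalent \cite[Th.~3.23]{Ga20b}. Lifting one of the unitaries gives a contradiction.
\end{proof}

The following is a version of the interpolation in \cite{Vo91}. Its point is that (i) contains a maximum rather than a sum.

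\begin{lemma}\label{paste}
Let $C$ be a separable $C^*$-algebra and $\alpha,\beta\colon A\to\Mc(C)$ be $*$-morphisms. Let $\phi_n\colon A\to C$ be maps converging to $\beta$ in the point-strict topology. After passing to a subsequence, there are maps $\psi_n\colon A\to C$ converging to $\alpha$ in the point-strict topology, and having the following properties for all $a,b\in A$.
\begin{enumerate}[\rm(i)]
\item With $\Delta(a):=\operatorname{dist}(\alpha(a)-\beta(a),C)$,
\begin{multline*}
\limsup\|\psi_n(ab)-\psi_n(a)\psi_n(b)\|\\
\le\max\bigl\{\limsup\|\phi_n(ab)-\phi_n(a)\phi_n(b)\|,\ \Delta(a)\Delta(b)\bigr\}.
\end{multline*}
\item $\limsup\|\psi_n(a)-\phi_n(a)\|\le\|\alpha(a)-\beta(a)\|$.
\item If $\Delta=0$, there are unitaries $u_n\in1+M_2(C)$, independent of $a$, with
$$\|u_n(\phi_n(a)\oplus\alpha(a))u_n^*-\psi_n(a)\oplus\beta(a)\|\to0.$$
\end{enumerate}
Moreover, $\psi_n$ vanishes on $\Ker\alpha\cap\Ker\phi_n$.
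\end{lemma}

\begin{proof}
Let $(e_n)$ be an approximate unit of $C$ that is quasi-central for $\alpha(A)\cup\beta(A)$. Pass to a subsequence of $(\phi_n)$ so that $\|e_n(\phi_n(a)-\beta(a))\|\to0$ for all $a$. Put $c_n=e_n^{1/2}$, $s_n=(1-e_n)^{1/2}$, and
$$\psi_n(a):=c_n\alpha(a)c_n+s_n\phi_n(a)s_n.$$
Then $\psi_n\to\alpha$ in the point-strict topology, and the last assertion is clear.

We compute in $\ell^\infty(\Mc(C))/c_0(\Mc(C))$ and drop the index $n$. There $e\phi(a)=e\beta(a)=\phi(a)e$, so $e$ commutes with the ranges of $\alpha$, $\beta$ and $\phi$. Hence $\psi-\phi=e(\alpha-\beta)$, which gives (ii).

The element $d=\phi(ab)-\phi(a)\phi(b)$ satisfies $ed=de=0$. Expanding the product gives
$$\psi(ab)-\psi(a)\psi(b)=d+e(1-e)(\alpha(a)-\beta(a))(\alpha(b)-\beta(b)).$$
The two terms are orthogonal, and $\|(1-e)y\|=\operatorname{dist}(y,C)$ for $y\in\Mc(C)$. This proves (i).

For (iii), take $u_n=\left(\begin{smallmatrix}s_n&c_n\\-c_n&s_n\end{smallmatrix}\right)$. The diagonal entries of $u(\phi\oplus\alpha)u^*$ are $\psi$ and $c^2\beta+s^2\alpha$, and the off-diagonal entries equal $cs(\alpha-\beta)$. Since $\Delta=0$, we have $s(\alpha-\beta)=0$, so this matrix is $\psi\oplus\beta$.
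\end{proof}

\section{Chains of ideals}\label{chains}

Throughout this section we work under the following assumptions.

\begin{setting}\label{setting}
Let $A$ be a separable nuclear $C^*$-algebra. Let $\Tc$ be a totally ordered set of ideals that contains $0$ and $A$ and is closed under intersections and closures of unions. A \emph{jump} is a pair $t=(I_t,I_t')$ of members of $\Tc$ with $I_t\subsetneq I_t'$ and no member strictly in between. We assume:
\begin{enumerate}[(1)]
\item $A/I$ satisfies the UCT for every $I\in\Tc$.
\item For every jump $t$ there is an embedding $\iota_t$ of $I_t'/I_t$ into an AF-algebra such that $\iota_{t*}$ vanishes on $H_{A/I_t}(I_t'/I_t)$.
\end{enumerate}
\end{setting}

We will show that $A$ is AF-embeddable. The chain $\Tc$ is compact in its order topology, and each function $I\mapsto\|a+I\|$ is continuous on it. If $(a_k)$ is dense in the unit ball of $A$, then $I\mapsto\sum2^{-k}\|a_k+I\|$ is a decreasing homeomorphism of $\Tc$ onto a compact subset of $\RR$. In particular there are only countably many jumps.

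\begin{remark}\label{partition}
Suppose that finitely many closed intervals cover $\Tc$, and that a finite set $\Lambda\subseteq\Tc$ contains their endpoints. Then two consecutive members of $\Lambda$ either form a jump or lie in one of these intervals. Indeed, an interval containing a point strictly between them contains both.
\end{remark}

\subsection{The morphisms attached to the jumps}
Let $D$ be the tensor product of $\Qc$ and the unitizations of the AF-algebras in Setting~\ref{setting}(2), and put $E:=D\otimes\Kc$. We regard each $\iota_t$ as taking values in $E$. We have $K_1(E)=0$, and $K_0(E)$ is a $\QQ$-vector space with order unit $[1_D]$.

Write $D$ as the closure of an increasing union of finite-dimensional unital subalgebras $D_l$. Put $E_l:=D_l\otimes M_l$ and $E_\infty:=\bigcup_lE_l$. A map is \emph{finite} if its range lies in some $E_l$. It is \emph{scalar} if its range lies in $1\otimes\Bc(\Hc)\subseteq\Mc(E)$, which we identify with $\Bc(\Hc)$. Direct sums of copies of $\Hc$ are identified with $\Hc$ through bijections of the standard bases. A faithful unital representation of $D_l$ on some $\CC^k$ then gives an injective $*$-morphism
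$$\Theta_l\colon D_l\otimes\Bc(\Hc)\to\Bc(\CC^k\otimes\Hc)\cong\Bc(\Hc).$$
It maps $E_l$ into $E_\infty$, and $\Theta_l\circ\pi_I$ is unitarily equivalent to $\pi_I$.

For maps $\phi,\psi\colon A\to M_k(\Mc(E))$, we write $\phi\simeq_{F,\varepsilon}\psi$ if $\|u\phi u^*-\psi\|_F<\varepsilon$ for some unitary $u\in1+M_k(E)$. Reordering finite summands, or adding zero summands to them, has no effect on this relation.

By Kasparov's theorem \cite{Ka80}, $\pi_I$ is an absorbing representation of $A/I$ in $\Mc(C\otimes\Kc)$ for every separable unital $C$. We use three consequences.
\begin{enumerate}[(K1)]
\item If a $*$-morphism $\mu\colon A\to\Mc(E)$ with $\mu(I)\subseteq E$ defines the zero class in $KK^1(A/I,E)$, then a unitary conjugate of $\mu\oplus\pi_I$ agrees with $\pi_I$ modulo $E$ \cite[\S15.12]{Bl98}.
\item Every class in $KK(A/I,E)$ is represented by a Cuntz pair $(\alpha,\pi_I)$ \cite[\S5.3]{CGSTW}.
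\item If $*$-morphisms $\phi,\psi\colon A/I\to C\otimes\Kc$ have the same $KK$-class, then $\phi\oplus\pi_I$ and $\psi\oplus\pi_I$ are approximately unitarily equivalent by unitaries in $1+M_2(C\otimes\Kc)$ \cite[Th.~3.8]{DE01}.
\end{enumerate}

\begin{lemma}\label{pairs}
There are $*$-morphisms $\alpha_t\colon A\to\Mc(E)$, indexed by the jumps, with the following properties.
\begin{enumerate}[\rm(i)]
\item $\Ker\alpha_t=I_t$, and $\alpha_t(a)-\pi_{I_t'}(a)\in E$ for all $a\in A$.
\item Let $\kappa_t\colon K_0(A/I_t)\to K_0(E)$ be induced by the Cuntz pair $(\alpha_t,\pi_{I_t'})$. If $I\in\Tc$ and $x\in K_0(A/I)$, then $\kappa_t$ annihilates the image of $x$ for all but finitely many $t$ with $I_t\supseteq I$.
\end{enumerate}
\end{lemma}

\begin{proof}
We first arrange (i), following \cite{Sp88,BD04}. The algebra $A$ acts on the Hilbert $E$-module $\overline{\iota_t(I_t'/I_t)E}$. By Kasparov's stabilization theorem this module is a direct summand of $E$. We thus obtain $\mu\colon A/I_t\to\Mc(E)$ whose restriction to $I_t'/I_t$ is injective, takes values in $E$, and induces $\iota_{t*}$.

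The resulting extension of $A/I_t'$ by $E$ has zero index map by Setting~\ref{setting}(2), and hence zero class by \eqref{uct}. By (K1), a unitary conjugate $\alpha_t$ of $\mu\oplus\pi_{I_t'}$ satisfies (i).

By (K2) and \eqref{uct}, we can add to $(\alpha_t,\pi_{I_t'})$ a Cuntz pair for $A/I_t'$ inducing any prescribed map on $K_0$. This preserves (i). We may therefore change $\kappa_t$ by any homomorphism that factors through $K_0(A/I_t')$.

Let $\Tc_0\subseteq\Tc$ be a countable dense set containing $0$ and the ends of all jumps. Each $I\in\Tc$ is the closure of the union of the members of $\Tc_0$ that it contains. By continuity of $K_0$, there is a sequence $x_k\in K_0(A/J_k)$, with $J_k\in\Tc_0$, such that each element of each $K_0(A/I)$ is the image of some $x_k$ with $J_k\subseteq I$.

Let $W_r(I)\subseteq K_0(A/I)\otimes\QQ$ be spanned by the images of those $x_k$ with $k\le r$ and $J_k\subseteq I$. Call $t$ \emph{$r$-regular} if $W_r(I_t)\to K_0(A/I_t')\otimes\QQ$ is injective. Suppose that two jumps have the same set $\{k\le r\mid J_k\subseteq I_t\}$, and that the lower one is not $r$-regular. Then $\dim W_r(I_t)$ is strictly smaller at the upper one. Hence, for fixed $r$, all but finitely many jumps are $r$-regular.

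Enumerate the jumps as $t_1,t_2,\dots$, and let $r(n)$ be the largest $r\in\{0,\dots,n\}$ for which $t_n$ is $r$-regular. If there are infinitely many jumps, then $r(n)\to\infty$. By regularity we can change $\kappa_{t_n}$ so that it vanishes on $W_{r(n)}(I_{t_n})$. This gives (ii).
\end{proof}

We keep these morphisms fixed. If $\phi$ and $\rho$ are $E$-valued maps vanishing on $I_t$, then the definition of $\kappa_t$ gives
\begin{equation}\label{kformula}
\phi\oplus\pi_{I_t'}\simeq_{F,\varepsilon}\rho\oplus\alpha_t\quad\Longrightarrow\quad\phi_*=\rho_*+\kappa_t.
\end{equation}
This holds on any given finitely generated subgroup of $K_0(A/I_t)$, provided that the maps are sufficiently multiplicative, $F$ is large, and $\varepsilon$ is small.

\subsection{Models}
For $I\in\Tc$ put
$$Z_I:=\{x\in K_0(A/I)\mid\kappa_t(x)=0\text{ for every jump $t$ with }I_t\supseteq I\}.$$

\begin{definition}\label{model}
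A \emph{model of level} $I\in\Tc$ is an asymptotically multiplicative sequence of finite maps $\phi_n\colon A\to E$, vanishing on $I$, such that for each $x\in Z_I$ we have $\phi_{n*}(x)=0$ in $K_0(E)$ for large $n$. It is \emph{standard} if the following also hold.
\begin{enumerate}[(S1)]
\item $\|\phi_n(a)\|\to\|a+I\|$ for all $a\in A$.
\item If $I=I_t$ for a jump $t$, there is a model $(\rho_n)$ of level $I_t'$ such that, for all $F$ and $\varepsilon$, we have $\phi_n\oplus\pi_{I_t'}\simeq_{F,\varepsilon}\rho_n\oplus\alpha_t$ for large $n$.
\end{enumerate}
\end{definition}

\begin{remark}\label{permanence}
A model of level $J\supseteq I$ is also a model of level $I$, and direct sums of models of level $I$ are models of level $I$. If $(\phi_n)$ is standard of level $I$ and $(\sigma_n)$ is a model of level $J\supsetneq I$, then $(\phi_n\oplus\sigma_n)$ is standard of level $I$. In (S2) one uses $\rho_n\oplus\sigma_n$.

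Since $Z_I$ is countable and $K_0(E)=\varinjlim K_0(E_l)$, every model $(\phi_n)$ admits integers $l(n)$ such that $\phi_n(A)\subseteq E_{l(n)}$ and each relation $\phi_{n*}(x)=0$ eventually holds in $K_0(E_{l(n)})$. Then $(\theta_n\circ\phi_n)$ is a model of the same level for arbitrary $*$-morphisms $\theta_n\colon E_{l(n)}\to E_\infty$.
\end{remark}

\begin{proposition}\label{existence}
For every $I\in\Tc$ there is a standard model of level $I$.
\end{proposition}

\begin{proof}
We first show that there is a scalar model of level $I$ converging to $\pi_I$ in the point-$*$-strong topology. Replacing $A$ by $A/I$, we may assume that $I=0$.

Fix a finitely generated $V\subseteq Z_0$, a finite set $F\subseteq A$, and $\varepsilon\in(0,1)$. Take $F$ so large and $\varepsilon$ so small that $(F,2\varepsilon)$-multiplicative maps induce homomorphisms on $V$, and that two such maps induce the same one if they are $2\varepsilon$-close on $F$. Call a representation of $A$ on $\Hc$ \emph{accessible} if it is the point-$*$-strong limit of maps $\phi_n\colon A\to\Kc$ satisfying
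$$\phi_{n*}|_V=0,\qquad\limsup\|\phi_n(ab)-\phi_n(a)\phi_n(b)\|\le\varepsilon\quad(a,b\in F).$$
By a diagonal argument, followed by compression to large matrix algebras, it suffices to prove that $\pi_0$ is accessible.

Accessibility is preserved by unitary equivalence, finite direct sums and point-$*$-strong limits, and hence by countable direct sums. By Lemma~\ref{close}, if some representation with kernel $J$ is accessible, then so is $\pi_J$.

Again by Lemma~\ref{close}, each point of $\Tc$ has a closed interval $\Uc$ as a neighbourhood such that, for $J,J'\in\Uc$, the representations $\pi_J$ and $\pi_{J'}$ have unitary conjugates that are $\varepsilon$-close on $F$. Apply Lemma~\ref{paste}(i),(ii) with $C=\Kc$. Since $\varepsilon^2\le\varepsilon$, we see that $\pi_J$ is accessible if $\pi_{J'}$ is.

Next let $t$ be a jump with $\pi_{I_t'}$ accessible, as witnessed by $(\phi_n)$. These maps also converge point-strictly in $\Mc(E)$. Lemma~\ref{paste} gives maps $\psi_n\colon A\to E$ converging to $\alpha_t$ and satisfying the same bound on multiplicativity. By \eqref{kformula} and $V\subseteq Z_0$, we have $\psi_{n*}|_V=0$ for large $n$. After perturbations tending to zero pointwise, we may assume that $\psi_n(A)\subseteq E_{l_n}$ and that $\psi_{n*}|_V=0$ in $K_0(E_{l_n})$.

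Let $\sigma$ be a faithful nondegenerate representation of $E$ on $\Hc$. Choose finite rank projections $p_n\to1$ strongly, with $p_n$ commuting with $\sigma(E_{l_n})$. The maps $p_n\sigma(\psi_n(\cdot))$ show that $\sigma\circ\alpha_t$ is accessible. Its kernel is $I_t$, so $\pi_{I_t}$ is accessible.

Now $\pi_A=0$ is accessible. By compactness of $\Tc$ and Remark~\ref{partition}, we reach $\pi_0$ in finitely many steps of the two kinds above. This proves the first assertion.

The model just constructed satisfies (S1), because the norm is strongly lower semicontinuous. It is therefore standard unless $I=I_t$ for a jump $t$. In that case take such a model $(\rho_n)$ of level $I_t'$, and apply Lemma~\ref{paste} to it with $\alpha=\alpha_t$ and $\beta=\pi_{I_t'}$. The resulting maps vanish on $I_t$, are asymptotically multiplicative, converge to $\alpha_t$, and satisfy (S2). We can perturb them to finite maps. They then form a model by \eqref{kformula}, and (S1) holds because $\Ker\alpha_t=I_t$.
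\end{proof}

We need the stable uniqueness theorem in a form that is locally uniform on $\Tc$.

\begin{lemma}\label{unique}
Let $I\in\Tc$, let $F\subseteq A$ be finite, and let $\varepsilon>0$. There are a closed interval $\Uc\subseteq\Tc$ that is a neighbourhood of $I$, with least element $I_\Uc$, a finitely generated subgroup $V\subseteq K_0(A/I_\Uc)$, a finite set $S\subseteq A$, and $\delta>0$ with the following property. If $\phi,\psi$ are finite $(S,\delta)$-multiplicative maps that vanish on $I_\Uc$, and $\phi_*=\psi_*\colon V\to K_0(E)$, then
$$\phi\oplus\pi_J\simeq_{F,\varepsilon}\psi\oplus\pi_J\quad\text{for every }J\in\Uc.$$
\end{lemma}

\begin{proof}
By Lemma~\ref{close}, $\pi_J$ has a unitary conjugate $\varepsilon/3$-close to $\pi_I$ on $F$ when $J$ is near $I$. So it suffices to obtain the conclusion for $J=I$, with $\varepsilon$ arbitrary.

Suppose that this is impossible. Choose intervals $\Uc_n$ shrinking to $I$, so that $K_0(A/I)=\varinjlim K_0(A/I_{\Uc_n})$. Choose finitely generated $V_n\subseteq K_0(A/I_{\Uc_n})$, each mapping into the next, whose images exhaust $K_0(A/I)$. For sufficiently large $S_n$ and small $\delta_n$ we get asymptotically multiplicative sequences of counterexamples $\phi_n,\psi_n\colon A\to M_{k_n}(D)$. They induce $*$-morphisms
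$$\Phi,\Psi\colon A/I\to R:=\prod M_{k_n}(D)\Big/\bigoplus M_{k_n}(D).$$

Since $D$ is AF and $\Qc$-stable, $K_1(R)=0$ and $K_0(R)$ is divisible. Cancellation of projections over $D$, together with $\phi_{n*}=\psi_{n*}$ on $V_n$, gives $\Phi_*=\Psi_*$ on $K_0(A/I)$. These facts already hold in a suitable separable unital subalgebra of $R$ containing both ranges; see \cite[\S1.2]{Sc20}.

By \eqref{uct} and (K3), there is a unitary $u\in1+M_2(R\otimes\Kc)$ with
$$\|u(\Phi\oplus\pi_I)u^*-\Psi\oplus\pi_I\|_F<\varepsilon.$$
We may take $u\in1+M_2(R\otimes M_N)$ for some $N$, and lift it to a sequence of unitaries $u_n$. For $a\in F$, the differences
$$u_n\bigl(\phi_n(a)\oplus(1_{k_n}\otimes\pi_I(a))\bigr)u_n^*-\psi_n(a)\oplus(1_{k_n}\otimes\pi_I(a))$$
define an element of $M_2\bigl((\prod M_{k_n}(D))\otimes\Kc\bigr)$. Their norms are therefore less than $\varepsilon$ for large $n$. Since $1_{k_n}\otimes\pi_I$ is unitarily equivalent to $\pi_I$, this is a contradiction.
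\end{proof}

\subsection{The embedding}
The next proposition says that one late term from each of finitely many models suffices to approximate a whole model of any level.

\begin{proposition}\label{improve}
Let $F\subseteq A$ be finite and $\varepsilon>0$. There is a finite set $\Lambda\subseteq\Tc$, containing $0$, with the following property. Let a standard model $(\phi_{I,n})_n$ of level $I$ be given for each $I\in\Lambda$. Let $m$ be sufficiently large, let $E_{l_0}$ contain the ranges of all $\phi_{I,m}$, and put
$$\Phi:=(\phi_{I,m})_{I\in\Lambda}\colon A\to\bigoplus_{I\in\Lambda}E_{l_0}.$$
Then for every $J\in\Tc$ there are a standard model $(\psi_n)$ of level $J$ and $*$-morphisms $\vartheta_n\colon\bigoplus_{I\in\Lambda}E_{l_0}\to E_\infty$ such that $\|\vartheta_n\circ\Phi-\psi_n\|_F<10\varepsilon$ for large $n$.
\end{proposition}

\begin{proof}
We omit $F$ from the notation $\simeq_{F,\varepsilon}$.

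\emph{Step 1: the choice of $\Lambda$ and $m$.}
Cover $\Tc$ by finitely many intervals $\Uc$ from Lemma~\ref{unique}, each with its own data $V,S,\delta$. For $I\supseteq I_\Uc$ in $\Tc$, let $V_I\subseteq V$ be the preimage of $Z_I$. Call a jump $t$ \emph{relevant} for $\Uc$ if $I_t\supseteq I_\Uc$ and $\kappa_t$ is nonzero on $V$. By Lemma~\ref{pairs}(ii) there are only finitely many relevant jumps. Let
$$\Lambda=\{0=L_0\subsetneq L_1\subsetneq\dots\subsetneq L_r=A\}$$
consist of the endpoints of the intervals and both ends of all relevant jumps.

If $I_t\in\Lambda$, let $(\rho_{t,n})_n$ be the model associated with $(\phi_{I_t,n})_n$ by (S2). Using \eqref{kformula}, choose $m$ so large that the following hold for all $n\ge m$.
\begin{enumerate}[(a)]
\item All $\phi_{I,n}$ and $\rho_{t,n}$ are $(S,\delta)$-multiplicative for the pairs attached to the intervals, and for the pairs that Lemma~\ref{close} attaches to $F$, $\varepsilon$ and the members of $\Lambda$. Also, $\phi_{I,n}$ satisfies the norm condition of that lemma for $I$.
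\item For each interval $\Uc$, the homomorphism $(\phi_{I,n})_*$ vanishes on $V_I$ if $I\supseteq I_\Uc$, and $(\rho_{t,n})_*$ vanishes on $V_{I_t'}$ if $I_t'\supseteq I_\Uc$. Moreover, $(\phi_{I_t,n})_*=\kappa_t$ on $V_{I_t'}$ if $I_t\supseteq I_\Uc$.
\item $\phi_{I_t,n}\oplus\pi_{I_t'}\simeq_\varepsilon\rho_{t,n}\oplus\alpha_t$.
\end{enumerate}

The case $J=A$ is trivial, so assume $L_{i_0}\subseteq J\subsetneq L_{i_0+1}$. If $J\notin\Lambda$, choose a standard model $(\phi_{J,n})_n$ of level $J$ by Proposition~\ref{existence}. From now on $n\ge m$ is so large that $\phi_{J,n}$ is as multiplicative as in (a), and $(\phi_{J,n})_*$ vanishes on $V_J$ whenever $J\supseteq I_\Uc$. Put $\chi_{i_0}:=\phi_{J,n}$, and $\chi_i:=\phi_{L_i,n}$ for $i>i_0$.

Let $l(n)$ be as in Remark~\ref{permanence}, chosen to work for all the given models. For $I\in\Lambda$, a \emph{coarse sum above $I$} is a finite direct sum of maps $\theta\circ\phi_{L,m}$, where $I\subseteq L\in\Lambda$ and $\theta\colon E_{l_0}\to E_\infty$ is a $*$-morphism. A \emph{fine sum above $I$} is defined in the same way, using $\phi_{L,n}$ and $E_{l(n)}$. Any choice of a fine sum above $I$ for each $n$ is a model of level $I$. All these sums are as multiplicative as in (a).

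\emph{Step 2: matching $K$-theory.}
Fix one of the intervals $\Uc$, and let $I\in\Lambda$ with $I\supseteq I_\Uc$. We claim that every homomorphism $\lambda\colon V\to K_0(E)$ vanishing on $V_I$ has the form $X_*-Y_*$, where $X$ is a coarse sum and $Y$ is a fine sum above $I$.

We use downward induction on $I$. If no relevant jump has $I_t\supseteq I$, then $V_I=V$ and $\lambda=0$. Otherwise let $t$ be the lowest such jump, and put $W=V_{I_t'}$. Then $V_I=W\cap\Ker\kappa_t$.

Let $\xi\colon W\to K_0(E_{l_0})$ be induced by $\phi_{I_t,m}$. By (b), $\Ker\xi\subseteq V_I$. Since $K_0(E)$ is divisible, $\lambda|_W=\mu\circ\xi$ for some $\mu\colon K_0(E_{l_0})\to K_0(E)$. Also by (b), we can choose $l\ge\max\{l_0,l(n)\}$ so that $\phi_{I_t,m}$ and $\phi_{I_t,n}$ induce the same homomorphism $W\to K_0(E_l)$.

Let $\theta'$ be the direct sum of $N$ copies of $\Theta_l|_{E_l}$. It sends each minimal projection of $E_{l_0}$ to a projection of class at least $N[1_D]$. For large $N$, the homomorphism $\mu+\theta'_*$ on $K_0(E_{l_0})$ is therefore positive, and so it is induced by a $*$-morphism $\theta\colon E_{l_0}\to E_\infty$. Now
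$$\lambda-(\theta\circ\phi_{I_t,m})_*+(\theta'\circ\phi_{I_t,n})_*$$
vanishes on $W$. The induction hypothesis for $I_t'$ proves the claim.

\emph{Step 3: one gap of $\Lambda$.}
For $i_0\le i<r$, we find a coarse sum $X'$ and a fine sum $Y'$ above $L_{i+1}$ such that $X_i:=\phi_{L_i,m}\oplus X'$ and $Y_i:=\chi_i\oplus Y'$ satisfy
\begin{equation}\label{gap}
X_i\oplus\pi_{L_{i+1}}\simeq_{3\varepsilon}Y_i\oplus\pi_{L_{i+1}}.
\end{equation}

Suppose first that $(L_i,L_{i+1})$ is not a jump. By Remark~\ref{partition}, both ideals lie in one interval $\Uc$. No relevant jump lies between them, so $V_{L_i}=V_{L_{i+1}}$. Hence $\chi_{i*}-(\phi_{L_i,m})_*$ vanishes on $V_{L_{i+1}}$. Step~2 gives $X'$ and $Y'$ with $X_{i*}=Y_{i*}$ on $V$, and Lemma~\ref{unique} gives \eqref{gap}.

Suppose next that $(L_i,L_{i+1})$ is a jump $t$. Then $\chi_i=\phi_{L_i,n}$. Take an interval $\Uc$ containing $L_{i+1}$, and write $\pi=\pi_{L_{i+1}}$. By (b), Step~2 and Lemma~\ref{unique}, there are $X'$ and $Y'$ with
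$$\rho_{t,m}\oplus X'\oplus\pi\simeq_\varepsilon\rho_{t,n}\oplus Y'\oplus\pi.$$
Combining this with (c), we obtain
$$X_i\oplus\pi\oplus\pi\simeq_\varepsilon\rho_{t,m}\oplus X'\oplus\alpha_t\oplus\pi\simeq_\varepsilon\rho_{t,n}\oplus Y'\oplus\alpha_t\oplus\pi\simeq_\varepsilon Y_i\oplus\pi\oplus\pi.$$
Since $\pi\oplus\pi$ is unitarily equivalent to $\pi$, this proves \eqref{gap}.

\emph{Step 4: assembling the gaps.}
For large $l$, the unitary in \eqref{gap} can be taken in $1+M_2(E_l)$, and $X_i,Y_i$ take values in $E_l$. For $i>i_0$, replace $X_i$ and $Y_i$ by $\Theta_l\circ X_i$ and $\Theta_l\circ Y_i$. This preserves \eqref{gap} and all the norms $\|X_i(a)\|$ and $\|Y_i(a)\|$. The new maps are scalar, and they are coarse and fine sums above $L_i$, respectively.

These maps vanish on $L_i$, and their norms dominate those of $\phi_{L_i,m}$ and $\phi_{L_i,n}$, respectively. By (a) and Lemma~\ref{close}, both $X_i^\infty$ and $Y_i^\infty$ have unitary conjugates $\varepsilon$-close to $\pi_{L_i}$ on $F$. With $X_r=Y_r=0$, this is also true for $i=r$.

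Thus in \eqref{gap} we can replace $\pi_{L_{i+1}}$ by $X_{i+1}^\infty$ or by $Y_{i+1}^\infty$, at the cost of a further $2\varepsilon$. The resulting unitaries can be approximated by unitaries supported on finitely many summands. Hence there are $N_i\ge1$ with
\begin{equation}\label{catalyst}
X_i\oplus\gamma^{N_i}\simeq_{5\varepsilon}Y_i\oplus\gamma^{N_i}\qquad\text{for }\gamma\in\{X_{i+1},Y_{i+1}\}.
\end{equation}

Put $k_{i_0}=1$ and $k_{i+1}=k_iN_i$, and define
$$X:=\bigoplus_{i=i_0}^{r}X_i^{k_i},\qquad\psi_n:=\bigoplus_{i=i_0}^{r}Y_i^{k_i}.$$
We pass from $X$ to $\psi_n$ in two rounds. First, for all $i<r$ with $i-i_0$ even, apply \eqref{catalyst} to
$$X_i^{k_i}\oplus X_{i+1}^{k_{i+1}}=(X_i\oplus X_{i+1}^{N_i})^{k_i}$$
in order to replace $X_i$ by $Y_i$. These blocks are disjoint, so the error of this round is less than $5\varepsilon$. Then, for all $i<r$ with $i-i_0$ odd, apply \eqref{catalyst} to the disjoint blocks $X_i^{k_i}\oplus Y_{i+1}^{k_{i+1}}$. We obtain $X\simeq_{10\varepsilon}\psi_n$.

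The unitary $u$ realizing this can be taken in $1+E_\infty$. Since $X$ is a coarse sum, $uXu^*=\vartheta_n\circ\Phi$ for a $*$-morphism $\vartheta_n$ into $E_\infty$. Finally, $\psi_n$ is the direct sum of $\phi_{J,n}$ and a fine sum above $L_{i_0+1}\supsetneq J$. By Remark~\ref{permanence}, $(\psi_n)$ is a standard model of level $J$.
\end{proof}

\begin{theorem}\label{chain}
In Setting~\ref{setting}, the algebra $A$ is AF-embeddable.
\end{theorem}

\begin{proof}
Let $F_1\subseteq F_2\subseteq\cdots$ be finite sets with dense union in $A$. Let $\Lambda_k$ be given by Proposition~\ref{improve} for $F_k$ and $\varepsilon=2^{-k}$. Start with standard models at the levels in $\Lambda_1$.

Suppose that standard models at the levels in $\Lambda_k$ have been chosen. Form $\Phi_k\colon A\to C_k$ as in Proposition~\ref{improve}, with $C_k$ finite-dimensional. Take $m$ so large that $\Phi_k$ is $(F_k,2^{-k})$-multiplicative and $\|\Phi_k(a)\|>\|a\|-2^{-k}$ for $a\in F_k$. This is possible since $0\in\Lambda_k$. Apply the proposition to each $J\in\Lambda_{k+1}$, and use the resulting standard models at stage $k+1$.

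If $m$ and $l_0$ are large enough at stage $k+1$, then the corresponding morphisms $\vartheta_m$ combine to a $*$-morphism $\omega_k\colon C_k\to C_{k+1}$ with
$$\|\omega_k\circ\Phi_k-\Phi_{k+1}\|_{F_k}<10\cdot2^{-k}.$$
The maps $\Phi_k$ therefore converge pointwise to a $*$-morphism from $A$ into the AF-algebra $\varinjlim(C_k,\omega_k)$. The norm of the image of $a\in\bigcup F_k$ is $\lim\|\Phi_k(a)\|=\|a\|$. So this morphism is injective.
\end{proof}

\section{AF-embeddable stably finite $C^*$-algebras}\label{finite}

This section is devoted to the following theorem. Group actions are assumed to be point-norm continuous.

\begin{theorem}\label{abstract}
Let a connected topological group $\Gamma$ act on a separable nuclear $C^*$-algebra $A$. Assume that $A/I$ satisfies the UCT for every $\Gamma$-invariant ideal $I$. Then the following are equivalent:
\begin{enumerate}[\rm(i)]
\item $A$ is AF-embeddable;
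\item $A$ is quasi-diagonal;
\item $A$ is stably finite.
\end{enumerate}
\end{theorem}

We record two consequences first.

\begin{corollary}\label{typeI}
A separable, nuclear, stably finite $C^*$-algebra all of whose quotients satisfy the UCT is AF-embeddable. In particular, every separable stably finite $C^*$-algebra of type~I is AF-embeddable.
\end{corollary}

\begin{proof}
Take $\Gamma$ trivial in Theorem~\ref{abstract}.
\end{proof}

Thus, if every separable nuclear $C^*$-algebra satisfies the UCT, the question of Blackadar and Kirchberg has a positive answer.

\begin{corollary}\label{crossed}
Let $B$ be a separable nuclear $C^*$-algebra all of whose quotients satisfy the UCT, for instance a type~I algebra or an AF-algebra. For every action of $\RR^c\times\ZZ^d$ on $B$, the crossed product is AF-embeddable if and only if it is stably finite.
\end{corollary}

\begin{proof}
The crossed product $A$ is nuclear and carries the dual action of the connected group $\Gamma=\RR^c\times\TT^d$. Let $I$ be an invariant ideal. Then $(A/I)\rtimes\Gamma$ is a quotient of $A\rtimes\Gamma$, which is stably isomorphic to $B$. So it satisfies the UCT. By Takai duality, $A/I$ is stably isomorphic to a crossed product of this algebra by $\RR^c\times\ZZ^d$, and hence satisfies the UCT. Now apply Theorem~\ref{abstract}.
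\end{proof}

The proof of Theorem~\ref{abstract} requires two lemmas. The first adapts the scaling element argument of \cite{BC82} and the construction of traces from states in \cite{BR92}.

\begin{lemma}\label{compact}
If $A$ is separable, nuclear and stably finite, and $J$ is a nonzero compact ideal of $A$, then $T_A(J)\ne\{0\}$.
\end{lemma}

\begin{proof}
We write $\precsim$ for Cuntz subequivalence, $\cu{b}$ for the Cuntz class of $b$, and $W(\cdot)$ for the Cuntz semigroup formed from finite matrices. Choose a full positive $a\in\Ped(J)$ of norm one, and put $B=\overline{aJa}$. By compactness, $(a-\eta)_+$ is full in $J$ for some $\eta\in(0,1)$. Hence $\cu{a}\le m\cu{(a-\eta)_+}$ for some $m$.

For $x,y\in W(B)$, write $x\preceq y$ if
$$x+z+k\cu1\le y+z+k\cu1\quad\text{in }W(A^+)$$
for some $z\in W(B)$ and $k\ge0$. This is a cancellative, translation invariant preorder with order unit $\cu a$.

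We claim that $\cu a\not\preceq0$. Otherwise there is $y=z+k\cu1$ with $\cu a+y\le y$, and then $N\cu a+y\le y$ for every $N$. Choose $n$ with $z\le n\cu a$, and put $c=a^{\oplus n}\oplus1_k$ and $c'=a^{\oplus m(n+1)}\oplus1_k$. Then
$$c\oplus a\precsim(c'-\eta)_+,\qquad\cu{c'}\le y\le\cu c.$$
By \cite[Prop.~2.4]{Ro92}, $c\oplus a\precsim(c-\varepsilon)_+$ for some $\varepsilon\in(0,1)$.

Let $g\colon[0,1]\to[0,1]$ be continuous, zero near $0$, and equal to $1$ on $[\varepsilon,1]$. The same proposition gives a matrix $v$ over $A^+$ such that $v^*v=g(c\oplus a)$ and $vv^*$ lies in the hereditary subalgebra generated by $(c-\varepsilon)_+\oplus0$. Then $(v^*v)v=v$, so $w=v+(1-v^*v)^{1/2}$ is an isometry. But $(0\oplus(a-\varepsilon)_+)w=0$, so $w$ is not unitary. This contradiction proves the claim.

The partially ordered group associated with $(W(B),\preceq)$ is therefore nonzero, and it has a state $f$ with $f(\cu a)=1$ \cite[Cor.~4.4]{Go86}. The regularization
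$$b\mapsto\sup_{\varepsilon>0}f(\cu{(b-\varepsilon)_+})$$
is a lower semicontinuous dimension function on $B$ \cite[Prop.~4.1]{Ro92}. It equals $d_\tau(b)=\lim\tau(b^{1/n})$ for a lower semicontinuous $2$-quasitrace $\tau$ \cite[Prop.~4.2]{ERS11}. As $B$ is nuclear, $\tau$ is a trace by Haagerup's theorem \cite{Ha14}; see \cite[Rem.~2.29(i)]{BlK04} for the nonunital case. We have $\|\tau\|=d_\tau(a)\in[1/m,1]$. Since $B$ is full and hereditary in $J$, the trace $\tau$ extends uniquely to a nonzero trace on $J$. Let $\tau^+$ be the extension of $\tau$ to $B^+$ with $\tau^+(1)=\|\tau\|$.

It remains to show that $\tau_*(x)=0$ for $x\in H_A(J)$. Let $B_\zeta$ be the hereditary subalgebra generated by $(a-\zeta)_+$. Then $K_0(J)=K_0(B)=\varinjlim K_0(B_\zeta)$ as $\zeta\to0$. We can thus write $x=[p]-[q]$, where $q\in M_n(\CC)$ is a projection of some rank $k$, $p\in q+M_n(B_\zeta)$ is a projection, and $p$ is equivalent to $q$ in $M_n(A^+)$.

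For $0<s<\zeta$ put
$$e_s=\min\{1,(a-s)_+/(\zeta-s)\},\qquad h_s=(s-a)_+.$$
These elements commute with $p$ and $q$, and $ph_s=qh_s$. If $s<t<\zeta$, then $e_s+h_t$ is invertible and $e_th_t=0$. Hence
$$\cu p+\cu{qe_t}\le\cu{pe_s}+\cu{qh_t}+\cu{qe_t}\le\cu{pe_s}+\cu q.$$
Since $\cu p=\cu q=k\cu1$, this says that $\cu{qe_t}\preceq\cu{pe_s}$. Consequently
$$k\,d_\tau(e_t)\le f(\cu{qe_t})\le f(\cu{pe_s})\le d_\tau(pe_{s/2})\le\tau^+(p).$$
Letting $t\to0$ gives $\tau^+(q)\le\tau^+(p)$, that is, $\tau_*(x)\ge0$. The same argument applies to $-x$.
\end{proof}

We use Schafhauser's theorem \cite[Th.~A]{Sc20} in the following form: a separable nuclear $C^*$-algebra that satisfies the UCT and has a faithful tracial state admits a trace-preserving embedding into a simple unital AF-algebra with a unique tracial state. The next lemma extends this to unbounded traces.

\begin{lemma}\label{unbounded}
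Let $J$ be a separable nuclear $C^*$-algebra satisfying the UCT, with a faithful trace $\tau$. Then there is an embedding $\iota$ of $J$ into an AF-algebra such that $\iota_*$ vanishes on $\Ker\tau_*$.
\end{lemma}

\begin{proof}
Let $h\in J$ be a strictly positive contraction, and put $h_n=(h-1/n)_+$, so that $d_\tau(h_n)<\infty$. Choose nonzero orthogonal projections $p_n\in\Qc$ with $d_\tau(h_n)\operatorname{tr}(p_n)\le2^{-n}$. The element $b=\sum2^{-n}h_n\otimes p_n$ is full in $J\otimes\Qc$. On the hereditary subalgebra $B$ generated by $b$, the trace $\tau\otimes\operatorname{tr}$ is faithful and bounded. A positive multiple of it extends to a faithful tracial state on $B^+$.

Schafhauser's theorem gives a trace-preserving embedding of $B^+$ into a simple unital AF-algebra $C$. Let $C'$ be the unital AF-algebra whose ordered $K_0$-group is the rational span in $\RR$ of the traces of the projections of $C$, with $[1]=1$. The trace of $C$ defines a positive unital homomorphism $K_0(C)\to K_0(C')$. It lifts to a $*$-morphism $C\to C'$, which is injective because $C$ is simple. By Brown's stable isomorphism theorem \cite{Br77}, we obtain embeddings
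$$J\hookrightarrow J\otimes\Qc\otimes\Kc\cong B\otimes\Kc\hookrightarrow C'\otimes\Kc.$$
Here the isomorphism is chosen to invert, on $K_0$, the inclusion of $B$. The composite induces a positive multiple of $\tau_*$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{abstract}]
Only (iii)$\Rightarrow$(i) needs proof, so assume that $A$ is stably finite. Consider the invariant ideals $I$ for which $A/I$ is stably finite. By \eqref{sf}, this family is closed under intersections. It is also closed under closures of increasing unions, by \eqref{sf} and the continuity of projections and $K_0$ under inductive limits. A maximal chain $\Tc$ in this family contains $0$ and $A$ and is closed under both operations. By Theorem~\ref{chain}, it remains to verify Setting~\ref{setting}(2).

Fix a jump $t$. Replace $A$ by $A/I_t$, and put $J=I_t'/I_t$. Then $A$ and $A/J$ are stably finite, and $J$ satisfies the UCT. By maximality of the chain,
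\begin{equation}\label{atom}
N\subseteq J\text{ an invariant ideal},\ A/N\text{ stably finite}\quad\Longrightarrow\quad N\in\{0,J\}.
\end{equation}

If $J$ has no nonzero compact ideal, then it embeds into $C_0((0,1],\Oc_2)$ by \cite[Th.~A]{Ga20}. That algebra has zero $K$-theory and is AF-embeddable \cite{Oz03}, so we are done. Assume therefore that $J$ contains a nonzero compact ideal $C_0$.

Every compact ideal $C$ is invariant. Indeed, $C$ is generated by $(a-\eta)_+$ for some $a\in C_+$ and $\eta>0$. If $g\in\Gamma$ and $\|g\cdot a-a\|<\eta$, then $(a-\eta)_+\precsim g\cdot a$, and so $C\subseteq g\cdot C$. The stabilizer of $C$ is thus an open subgroup of $\Gamma$, and $\Gamma$ is connected.

Call a compact ideal $C$ with $C_0\subseteq C\subseteq J$ \emph{controlled} if no nonzero trace in $T_A(C)$ vanishes on $C_0$. The ideal $C_0$ is controlled. By Lemma~\ref{traces}(i), the sum of two controlled ideals is controlled. Let $L$ be the closure of the union of all controlled ideals. It is nonzero and invariant.

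We show that $A/L$ is stably finite. Let $p\in M_n(A/L)$ be a projection of class zero. Since $A/J$ is stably finite, $p\in M_n(J/L)$. By continuity, for some controlled $C$ it lifts to a projection $p'\in M_n(J/C)$ with $[p']=0$ in $K_0(A/C)$. Let $C'/C$ be the ideal generated by the entries of $p'$. Both $C$ and $C'/C$ are compact, so $C'$ is compact.

If $\tau\in T_A(C')$ vanishes on $C_0$, then it vanishes on $C$. By Lemma~\ref{traces}(ii) it then vanishes on $p'$, and hence on $C'$. So $C'$ is controlled, which gives $C'\subseteq L$ and $p=0$. Thus $A/L$ is stably finite, and $L=J$ by \eqref{atom}.

Choose controlled ideals $C_0\subseteq C_1\subseteq\cdots$ with dense union in $J$, and positive elements $a_n\in\Ped(C_n)$ that are full in $C_n$. By Lemma~\ref{compact}, the compact set $\{\tau\in T_A(C_n)\mid\tau(a_n)=1\}$ is nonempty. The continuous function $\tau\mapsto\tau(a_0)$ is strictly positive on it, because $C_n$ is controlled. Therefore
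$$\Omega_n:=\{\tau\in T_A(C_n)\mid\tau(a_0)=1\}$$
is nonempty and compact, and restriction maps $\Omega_{n+1}$ continuously into $\Omega_n$. We have $\Ped(J)=\bigcup\Ped(C_n)$, and $H_A(J)$ is the union of the images of the groups $H_A(C_n)$. So a point of $\varprojlim\Omega_n$ gives a nonzero trace in $T_A(J)$.

Let $N\subsetneq J$ be the intersection of the kernels of all traces in $T_A(J)$. This is an invariant ideal. By separability it is the intersection of the kernels of countably many $\tau_k\in T_A(J)$. Choose $c_k>0$ with $\sum_kc_k\tau_k(a_n)<\infty$ for every $n$. Then $\tau=\sum c_k\tau_k$ belongs to $T_A(J)$ and has kernel $N$.

A projection over $A/N$ of class zero lies over $J/N$, and it is zero by Lemma~\ref{traces}(ii). Hence $A/N$ is stably finite, and $N=0$ by \eqref{atom}. Thus $\tau$ is faithful, and Lemma~\ref{unbounded} provides the required embedding of $J$.
\end{proof}

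\section{AF-embeddability of almost connected groups}\label{groups}

We now come to the main result, Theorem~\ref{main}. Recall that a locally compact group $G$ is almost connected if its quotient by the identity component $G_0$ is compact. The link with Section~\ref{finite} is the following consequence of classical structure theory.

\begin{lemma}\label{structure}
Let $G$ be a connected Lie group, and let $A$ be $C^*(G)$ or $C^*_r(G)$. Then $A$ is stably isomorphic to $B\rtimes\RR^c$ for some separable type~I $C^*$-algebra $B$ and some $c\ge0$.
\end{lemma}

\begin{proof}
Let $L$ be the closure of $[G,G]$, and let $\fl\subseteq\fg$ be the Lie algebras of $L$ and $G$. By Chevalley's theorem, the derived algebra of a linear Lie algebra is algebraic. Hence $\Ad([G,G])$ is closed in $\mathrm{GL}(\fg)$, and so $\ad\fl=\ad[\fg,\fg]$. It follows that $\fl$ is the direct product of $[\fg,\fg]$ and a central subalgebra of $\fg$. By the theorems of Ado and Chevalley, $\fl$ is isomorphic to the Lie algebra of a real linear algebraic group. A connected Lie group with such a Lie algebra is of type~I \cite[Prop.~2.1]{Di69}.

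The dual group of $G/L$ acts on $C^*(G)$ by multiplication with characters. Green's imprimitivity theorem \cite[Ch.~4]{Wi07} shows that
$$C^*(G)\rtimes\widehat{G/L}\cong C_0(G/L)\rtimes G$$
is Morita equivalent to $C^*(L)$, and hence of type~I. The identity component $\Gamma\cong\RR^c$ of $\widehat{G/L}$ is an open subgroup. So $C^*(G)\rtimes\Gamma$ is a $C^*$-subalgebra of this algebra, and is of type~I as well. The action of $\Gamma$ descends to $C^*_r(G)$, and $C^*_r(G)\rtimes\Gamma$ is a quotient of $C^*(G)\rtimes\Gamma$. In both cases we take $B=A\rtimes\Gamma$ and apply Takai duality.
\end{proof}

\begin{theorem}\label{main}
Let $G$ be a second countable, almost connected, locally compact group, and let $A$ be $C^*(G)$ or $C^*_r(G)$. The following are equivalent:
\begin{enumerate}[\rm(i)]
\item $A$ is AF-embeddable;
\item $A$ is quasi-diagonal;
\item $A$ is stably finite;
\item no nonzero projection in a matrix algebra over $A$ has class zero in $K_0(A)$.
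\end{enumerate}
\end{theorem}

\begin{proof}
In view of \eqref{sf}, only (iii)$\Rightarrow$(i) needs proof. Both properties pass to subalgebras and are invariant under stable isomorphism. If $G$ is a connected Lie group, the implication follows from Lemma~\ref{structure} and Corollary~\ref{crossed}.

Suppose next that $G$ is a Lie group with $r<\infty$ components. Let $A_0$ be the corresponding full or reduced algebra of $G_0$. Then $A_0\subseteq A$, so $A_0$ is stably finite and hence AF-embeddable. Induction from $G_0$ to $G$ gives a $*$-morphism $A\to M_r(A_0)$, and this morphism is injective. In the full case, this is because every representation of $G$ is contained in the one induced from its restriction to $G_0$. In the reduced case, it is because the regular representation of $G_0$ induces that of $G$. Thus $A$ is AF-embeddable.

In general, the Gleason--Yamabe theorem gives decreasing compact normal subgroups $K_n$ with trivial intersection, such that each $G/K_n$ is a Lie group with finitely many components. The normalized Haar measures of the $K_n$ define increasing central projections $p_n\in\Mc(A)$ converging strictly to $1$. The algebra $p_nA$ is the corresponding full or reduced algebra of $G/K_n$. It is stably finite, and so AF-embeddable by the previous case. Hence so is $A=\bigoplus_n(p_n-p_{n-1})A$, where $p_0=0$.
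\end{proof}

\begin{corollary}\label{unimodular}
If $G$ is second countable, almost connected and unimodular, then $C^*_r(G)$ is AF-embeddable. If $G$ is also amenable, then $C^*(G)$ is AF-embeddable.
\end{corollary}

\begin{proof}
The Plancherel weight is a faithful, densely defined, lower semicontinuous trace on $C^*_r(G)$. Its pairing with the class of a nonzero projection is strictly positive. So condition (iv) of Theorem~\ref{main} holds.
\end{proof}

\begin{corollary}
Let $G$ be a connected, simply connected, solvable Lie group whose dimension is not divisible by $4$. Then $C^*(G)$ is AF-embeddable if and only if $C^*(G)\otimes\Kc$ contains no nonzero projection.
\end{corollary}

\begin{proof}
By \cite[Th.~3.1]{BB23}, for these groups the latter condition is equivalent to stable finiteness. Now use Theorem~\ref{main}.
\end{proof}

\begin{example}[Semidirect products]
Let a connected semisimple Lie group $S$ act on a connected nilpotent Lie group $N$. Then $N\rtimes S$ is unimodular, so its reduced $C^*$-algebra is AF-embeddable. This includes $\RR^n\rtimes\mathrm{SL}(n,\RR)$, the connected Poincar\'e groups and the Jacobi groups. Likewise, $C^*(\RR^n\rtimes\RR^k)$ is AF-embeddable for every action of $\RR^k$ by matrices of determinant one, with no condition on the weights.

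Unimodularity cannot simply be omitted from Corollary~\ref{unimodular}, since the $C^*$-algebra of the $ax+b$-group is not quasi-diagonal \cite[Th.~2.15]{BB18}.
\end{example}

\section{On primitive quotients and the $T_1$ condition}\label{primitive}

The question whether a $C^*$-algebra is AF-embeddable when all its primitive quotients are is raised in \cite[\S6]{BB21}. It is answered there for simply connected solvable Lie groups. Our results give a positive answer more generally, under a weaker assumption on the quotients.

\begin{corollary}\label{residual}
Let $A$ be as in Theorem~\ref{abstract} or Theorem~\ref{main}. If $A$ has a separating family of stably finite quotients, then $A$ is AF-embeddable.
\end{corollary}

\begin{proof}
A projection of class zero vanishes in every stably finite quotient. So $A$ satisfies \eqref{sf}.
\end{proof}

\begin{corollary}\label{T1}
Let $G$ be a second countable, connected, locally compact group such that $\Prim(G)$ is $T_1$. Then $C^*(G)$ and $C^*_r(G)$ are AF-embeddable.
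\end{corollary}

\begin{proof}
By \cite[Th.~6.5]{BB21}, every primitive quotient of $C^*(G)$ is AF-embeddable, and hence stably finite. The primitive quotients of $C^*_r(G)$ are among these. Corollary~\ref{residual} therefore applies to both algebras.
\end{proof}

\begin{example}[Central quotients]
The $T_1$ condition passes to quotient groups. So Corollary~\ref{T1} applies to the quotient of any group covered by \cite[Th.~5.3]{BB21} by a discrete central subgroup. The criterion of \cite{Ga20} need not apply to such a quotient, even in the nilpotent case. For instance, the quotient of the three-dimensional Heisenberg group by a lattice in its centre has infinitely many open points in its primitive ideal space.
\end{example}

\begin{thebibliography}{CGSTW}

\bibitem[BB18]{BB18} I.~Belti\c t\u a, D.~Belti\c t\u a, Quasidiagonality of $C^*$-algebras of solvable Lie groups. arXiv:1701.05509.

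\bibitem[BB21]{BB21} I.~Belti\c t\u a, D.~Belti\c t\u a, AF-embeddability for Lie groups with $T_1$ primitive ideal spaces. arXiv:2004.11010.

\bibitem[BB23]{BB23} I.~Belti\c t\u a, D.~Belti\c t\u a, On stably finiteness for $C^*$-algebras of exponential solvable Lie groups. arXiv:2108.11148.

\bibitem[Bl98]{Bl98} B.~Blackadar, \emph{$K$-theory for operator algebras}, 2nd ed. Cambridge Univ. Press, 1998.

\bibitem[BC82]{BC82} B.~Blackadar, J.~Cuntz, The structure of stable algebraically simple $C^*$-algebras. \emph{Amer. J. Math.} 104 (1982).

\bibitem[BK97]{BK97} B.~Blackadar, E.~Kirchberg, Generalized inductive limits of finite-dimensional $C^*$-algebras. \emph{Math. Ann.} 307 (1997).

\bibitem[BR92]{BR92} B.~Blackadar, M.~R\o rdam, Extending states on preordered semigroups and the existence of quasitraces on $C^*$-algebras. \emph{J. Algebra} 152 (1992).

\bibitem[BlK04]{BlK04} E.~Blanchard, E.~Kirchberg, Non-simple purely infinite $C^*$-algebras: the Hausdorff case. \emph{J. Funct. Anal.} 207 (2004).

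\bibitem[Br77]{Br77} L.G.~Brown, Stable isomorphism of hereditary subalgebras of $C^*$-algebras. \emph{Pacific J. Math.} 71 (1977).

\bibitem[BD04]{BD04} N.P.~Brown, M.~Dadarlat, Extensions of quasidiagonal $C^*$-algebras and $K$-theory. In: \emph{Operator algebras and applications}, Adv. Stud. Pure Math. 38, 2004.

\bibitem[BO08]{BO08} N.P.~Brown, N.~Ozawa, \emph{$C^*$-algebras and finite-dimensional approximations}. Amer. Math. Soc., 2008.

\bibitem[CGSTW]{CGSTW} J.R.~Carri\'on, J.~Gabe, C.~Schafhauser, A.~Tikuisis, S.~White, Classifying $*$-homomorphisms I: Unital simple nuclear $C^*$-algebras. arXiv:2307.06480.

\bibitem[Da05]{Da05} M.~Dadarlat, On the topology of the Kasparov groups and its applications. \emph{J. Funct. Anal.} 228 (2005).

\bibitem[DE01]{DE01} M.~Dadarlat, S.~Eilers, Asymptotic unitary equivalence in $KK$-theory. \emph{$K$-Theory} 23 (2001).

\bibitem[Di69]{Di69} J.~Dixmier, Sur la repr\'esentation r\'eguli\`ere d'un groupe localement compact connexe. \emph{Ann. Sci. \'Ecole Norm. Sup.} (4) 2 (1969).

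\bibitem[ERS11]{ERS11} G.A.~Elliott, L.~Robert, L.~Santiago, The cone of lower semicontinuous traces on a $C^*$-algebra. \emph{Amer. J. Math.} 133 (2011).

\bibitem[Ga20]{Ga20} J.~Gabe, Traceless AF embeddings and unsuspended $E$-theory. \emph{Geom. Funct. Anal.} 30 (2020).

\bibitem[Ga20b]{Ga20b} J.~Gabe, A new proof of Kirchberg's $\Oc_2$-stable classification. \emph{J. Reine Angew. Math.} 761 (2020).

\bibitem[Go86]{Go86} K.R.~Goodearl, \emph{Partially ordered abelian groups with interpolation}. Amer. Math. Soc., 1986.

\bibitem[Ha14]{Ha14} U.~Haagerup, Quasitraces on exact $C^*$-algebras are traces. \emph{C. R. Math. Acad. Sci. Soc. R. Can.} 36 (2014).

\bibitem[Ka80]{Ka80} G.G.~Kasparov, Hilbert $C^*$-modules: theorems of Stinespring and Voiculescu. \emph{J. Operator Theory} 4 (1980).

\bibitem[Mo21]{Mo21} I.~Moutzouris, Extensions of quasidiagonal $C^*$-algebras and controlling the $K_0$-map of embeddings. arXiv:2112.03224.

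\bibitem[Oz03]{Oz03} N.~Ozawa, Homotopy invariance of AF-embeddability. \emph{Geom. Funct. Anal.} 13 (2003).

\bibitem[Pe79]{Pe79} G.K.~Pedersen, \emph{$C^*$-algebras and their automorphism groups}. Academic Press, 1979.

\bibitem[Pi83]{Pi83} M.~Pimsner, Embedding some transformation group $C^*$-algebras into AF-algebras. \emph{Ergodic Theory Dynam. Systems} 3 (1983).

\bibitem[R\o92]{Ro92} M.~R\o rdam, On the structure of simple $C^*$-algebras tensored with a UHF-algebra, II. \emph{J. Funct. Anal.} 107 (1992).

\bibitem[RS87]{RS87} J.~Rosenberg, C.~Schochet, The K\"unneth theorem and the universal coefficient theorem for Kasparov's generalized $K$-functor. \emph{Duke Math. J.} 55 (1987).

\bibitem[Sc20]{Sc20} C.~Schafhauser, Subalgebras of simple AF-algebras. \emph{Ann. of Math.} (2) 192 (2020).

\bibitem[Sc26]{Sc26} C.~Schafhauser, On the AF embedding problem. arXiv:2611.27471.

\bibitem[Sp88]{Sp88} J.S.~Spielberg, Embedding $C^*$-algebra extensions into AF algebras. \emph{J. Funct. Anal.} 81 (1988).

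\bibitem[TWW17]{TWW17} A.~Tikuisis, S.~White, W.~Winter, Quasidiagonality of nuclear $C^*$-algebras. \emph{Ann. of Math.} (2) 185 (2017).

\bibitem[Vo91]{Vo91} D.~Voiculescu, A note on quasi-diagonal $C^*$-algebras and homotopy. \emph{Duke Math. J.} 62 (1991).

\bibitem[Wi07]{Wi07} D.P.~Williams, \emph{Crossed products of $C^*$-algebras}. Amer. Math. Soc., 2007.

\end{thebibliography}

\end{document}
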